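\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tO}{\widetilde{O}}

\title{Robustness Implies Privacy in Polynomial Time,\\ at Nearly the Fingerprinting Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

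\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time, black-box transformation from robust estimators to $(\eps,\delta)$-differentially private ones.
Suppose that an estimator achieves error $\alpha$ from $n$ samples, in a norm of effective dimension $D$, even after an adversary deletes a constant fraction of them.
For any constant $c>0$, we obtain a private estimator with error $2\alpha$ that uses $\tO((nD^{c}+\sqrt{nD})/\eps)$ samples and polynomially many calls to the original one.
Earlier black-box transformations either take exponential time or use $n\sqrt D/\eps$ samples.
The term $\sqrt{nD}/\eps$ matches the fingerprinting lower bound, and without an assumption such as tolerance to deletions, $n\sqrt D/\eps$ samples are necessary.
Our main technical tool is a form of individual privacy accounting that tracks small groups of users and stops an influential group from being sampled together.
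\end{abstract}

\tableofcontents

\section{Introduction}

How many more samples does an estimation task need under \emph{differential privacy} (DP)~\cite{DMNS06}?
For many high-dimensional tasks the lower bounds are now well understood, thanks to the fingerprinting method~\cite{BUV14}.
Kamath, Mouzakis, and Singhal~\cite{KMS22} extended this method to exponential families, and found that the answer depends on the norm.
For the covariance of a $d$-dimensional Gaussian, Frobenius estimation takes about $d^2$ samples with or without privacy.
Spectral estimation has a \emph{statistical gap}: privacy raises its cost from $d$ to $d^{3/2}$.

These bounds follow one pattern.
Let $n$ be the non-private sample complexity and $D$ the number of parameters.
In both cases the private sample complexity is about $n+\sqrt{nD}$, and the same formula describes Gaussian mean estimation and one-way marginals.
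The efficient algorithms that attain it, however, were designed one problem at a time.

Two general approaches are known.
Sample-and-aggregate~\cite{NRS07} is efficient and treats the non-private estimator as a black box, but it uses about $n\sqrt D$ samples.
The transformations from robustness to privacy~\cite{AUZ23,HKMN23} use about $n+D$ samples, but they search over all nearby datasets and so take exponential time in general.
Making them efficient has required opening up the robust estimator, for instance through a sum-of-squares proof of its correctness~\cite{HKMN23}.
This leaves a basic question: does an efficient robust estimator always yield an efficient private one with nearly optimal sample complexity?

\subsection{Our Results}

We show that it does, for approximate DP and error measured in any fixed norm.
The estimator need only be \emph{resilient}: it should stay accurate when an adversary deletes an $\eta$ fraction of the sample (Definition~\ref{def:resilient}).
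Robust estimators can be made resilient at constant cost, and many non-robust ones, such as the sample mean and covariance of a Gaussian, already are.

The norm enters through its \emph{effective dimension} $D$ (Section~\ref{sec:prelim}).
This is $d$ for the Euclidean norm on $\R^d$, $O(d\log d)$ for the $\ell_\infty$-norm, and $O(d^2)$ for both the spectral and Frobenius norms on $d\times d$ matrices.

\begin{theorem}[Informal version of Theorem~\ref{thm:main}]\label{thm:informal1}
Fix a constant $c>0$.
Suppose that an estimator has error $\alpha$ on $n$ or more samples and is resilient to the deletion of an $\eta$ fraction of them.
Then there is an $(\eps,\delta)$-DP estimator with error $2\alpha$ that uses
\[
\tO\left(\frac{nD^{c}+\sqrt{nD/\eta}}{\eps}\right)
\]
samples. It runs in polynomial time given black-box access to the original estimator.
\end{theorem}

Privacy holds for all datasets and all black boxes; resilience is used only for accuracy.
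For constant $\eta$ and $n\ge D$, the theorem gives $\tO(n^{1+c}/\eps)$ samples.
To our knowledge, it is the first polynomial-time black-box transformation whose overhead in this regime is below $\sqrt D$ by a polynomial factor.
For $n\ll D$, it also uses fewer samples than the $n+D$ of the exponential-time transformations.

Known robust algorithms can be plugged in without inspecting them (Corollary~\ref{cor:robust}).
For example, Diakonikolas, Kane, Stewart, and Sun~\cite{DKSS21} robustly learn a zero-field Ising model under Dobrushin's condition, to constant Frobenius error, in polynomial time from $\tO(d^2)$ samples.
Our transformation makes this private with $\tO(d^{2+c}/\eps)$ samples, where sample-and-aggregate would use about $d^3/\eps$.

The fingerprinting bound of~\cite{KMS22} shows that both the rate and the hypothesis are the right ones.

\begin{theorem}[Informal version of Propositions~\ref{prop:lb1} and~\ref{prop:lb2}]
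For all large $n\le D$, there is a task with a resilient $n$-sample estimator that requires $\Omega(\sqrt{nD}/\eps)$ samples under $(\eps,\delta)$-DP.
Without resilience, there is a task with an $n$-sample estimator that requires $\Omega(n\sqrt D/\eps)$ samples.
\end{theorem}

Thus, for constant $\eta$ and $n\le D^{1-2c}$, Theorem~\ref{thm:informal1} is optimal in the worst case up to logarithmic factors, even among inefficient algorithms.
Up to a factor of $\tO(D^c)$, the statistical gap of a resilient problem is never larger than the one that fingerprinting exhibits for Gaussians.

\subsection{Our Techniques}

We average the estimator over random subsamples, each containing an $n/N$ fraction of a dataset of size $N$.
Suppose that its values lie in a unit ball.
One user can move the average by $n/N$, and adding Gaussian noise at that scale requires $N\approx n\sqrt D$.
By Parseval's identity, though, the \emph{squared} influences of all users sum to only about $n/N$.
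A typical user therefore has influence $\sqrt n/N$, which would permit $N\approx\sqrt{nD}$.
Our task is to turn this average-case bound into a worst-case one.

We release the average gradually, in many very noisy rounds, and remove users who have accumulated too much influence, in the spirit of individual privacy accounting~\cite{FZ21}.
Few users are removed, so resilience preserves accuracy.
The difficulty is that, for a black box, the influence of one user depends on the records of the others.
User $j$ may be influential only when user $i$ is present.
Removing $j$ then reveals $i$, and may set off a cascade of further removals.

Our solution is to track \emph{groups} of up to $k$ users.
A group that exhausts its budget is \emph{banned}: whenever all of its members are drawn together, they are dropped from that subsample.
Banning $\{i,j\}$ changes only the subsamples that contain $i$, so this decision need not be private with respect to $i$.
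The decisions for groups without $i$ are private because they use noisy counters.
The effect of $i$ on the counter of a group $I$ is controlled by the counter of $I\cup\{i\}$, which has a much smaller budget.
The hierarchy ends at size $k$, because subsampling makes interactions of higher order negligible.

\subsection{Related Work}

The connection between robustness and privacy goes back to Dwork and Lei~\cite{DL09}.
Liu, Kong, and Oh~\cite{LKO22} gave an exponential-time framework based on resilience, a notion introduced in~\cite{SCV18}.
The closest results to ours are the black-box transformations of Asi, Ullman, and Zakynthinou~\cite{AUZ23} and of Hopkins, Kamath, Majid, and Narayanan~\cite{HKMN23}.
These also give pure DP, which ours does not.
Efficient versions are known for particular convex relaxations~\cite{KMV22,HKMN23}, and efficient high-dimensional forms of sample-and-aggregate appear in~\cite{AL22,TCKMS22}.
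Afzali et al.~\cite{AABKLMS26} recently gave a black-box transformation for density estimation, with quadratic overhead in the agnostic case.

For real-valued black boxes, the trade-off between the number of calls and the fraction of the data used in each call is studied in~\cite{LRSS25,SS25}.
The exponential query lower bounds there concern calls on nearly all of the data, whereas each of our calls uses a small fraction.
The covariance lower bounds of~\cite{KMS22} were extended by Narayanan~\cite{Nar23} and by Portella and Harvey~\cite{PH24}.

We use several existing tools: per-user privacy filters~\cite{FZ21}, the viewpoint of joint DP~\cite{KPRU14}, binary-tree counters~\cite{DNPR10,CSS11}, biased Fourier analysis~\cite{OD14}, and iterative shrinking of a clipping ball~\cite{BDKU20}.
The new ingredients are the banning rule and the hierarchy of group budgets.

\section{Preliminaries}\label{sec:prelim}

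\textbf{General Notation.}
We write $[N]=\{1,\dots,N\}$, $A+i=A\cup\{i\}$, and $A-i=A\setminus\{i\}$.
By $S\sim_\gamma A$ we mean that $S$ contains each element of $A$ independently with probability $\gamma$.
The letter $g$ denotes a standard Gaussian vector in $\R^d$.
Running times count arithmetic operations, random draws, norm evaluations, and calls to the black box.

\medskip
\noindent\textbf{Norms.}
Error is measured in a norm $\|\cdot\|$ on $\R^d$, scaled so that $\|v\|_2\le\|v\|$ for all $v$.
Its \emph{effective dimension} is any known number $D\ge\max\{1,(\E\|g\|)^2\}$.
For example, we can take $D=4d^2$ for $\sqrt d$ times the spectral norm on $d\times d$ matrices.

\begin{fact}\label{fact:norm}
We have $\|v\|\le2\sqrt D\,\|v\|_2$ for all $v$, and $d\le2D$.
For $\beta\le1/e$, we have $\Pr[\|g\|>3\sqrt{D\ln(1/\beta)}]\le\beta$.
\end{fact}
\begin{proof}
If $\|v\|_2=1$, Jensen's inequality gives $\E\|g\|\ge\E\|\langle g,v\rangle v\|=\sqrt{2/\pi}\,\|v\|$.
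So the norm is $\sqrt{\pi D/2}$-Lipschitz, and the tail bound follows from Gaussian concentration.
Finally, $\E\|g\|\ge\E\|g\|_1/\sqrt d=\sqrt{2d/\pi}$.
\end{proof}

\subsection{Privacy Preliminaries}

\begin{definition}[\cite{DMNS06,DKMMN06}]
A randomized algorithm $M$ is $(\eps,\delta)$-DP if $\Pr[M(X)\in E]\le e^\eps\Pr[M(X')\in E]+\delta$ for all events $E$ and all datasets $X,X'$ that differ in one record.
\end{definition}

\begin{fact}[Stability-based mode; see~\cite{Vad17}]\label{fact:mode}
There are a constant $C$ and a polynomial-time $(\eps,\beta)$-DP algorithm with the following guarantee, for $\eps\le1$ and $\beta\le1/4$.
Given $m\ge C\ln(1/\beta)/\eps$ items from any domain, of which at least $3m/4$ are equal, it outputs the common item with probability at least $1-\beta$.
\end{fact}

We need the following standard form of adaptive Gaussian composition.

\begin{lemma}\label{lem:gauss}
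Let $P$ and $Q$ be two laws for $(\omega,y_1,\dots,y_s)$ with the same marginal on $\omega$.
Suppose that, given $(\omega,y_{<j})$, the vector $y_j$ has law $\cN(a_j,v_j^2\mathbb I)$ under $P$ and $\cN(b_j,v_j^2\mathbb I)$ under $Q$.
Here $a_j,b_j$ are functions of $(\omega,y_{<j})$, and $v_j>0$ is fixed.
Let $\kappa=\sum_j\|a_j-b_j\|_2^2/v_j^2$ and $\beta\le1/e$.
Then, for every event $E$,
\[
P(E)\le e\,Q(E)+\beta+P\left(\kappa>\frac1{8\ln(1/\beta)}\right).
\]
\end{lemma}
\begin{proof}
We have $\ln(dP/dQ)=W+\kappa/2$, where $W=\sum_j\langle a_j-b_j,y_j-a_j\rangle/v_j^2$.
Under $P$, the variable $\exp(xW-x^2\kappa/2)$ has mean $1$ for each $x$.
Take $x=4\ln(1/\beta)$.
By Markov's inequality, the event that $W>1/2$ and $\kappa\le1/(8\ln(1/\beta))$ has $P$-probability at most $\beta$.
Outside this event and the one in the statement, $dP/dQ\le e$.
\end{proof}

\subsection{Resilient and Robust Estimators}

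Let $\cP$ be a family of distributions and $\theta\colon\cP\to\R^d$ the parameter of interest.
An \emph{estimator} $\cA$ is a possibly randomized algorithm that maps each finite sequence of records to a vector in $\R^d$.

\begin{definition}\label{def:resilient}
The estimator $\cA$ is \emph{$(n,\eta,\alpha)$-resilient} if, for all $P\in\cP$ and $m\ge n$, the following holds with probability at least $0.99$ over $X\sim P^{m}$.
Every $X'$ obtained by deleting at most $\eta m$ records of $X$ satisfies $\Pr_{\cA}[\|\cA(X')-\theta(P)\|\le\alpha]\ge0.99$.
\end{definition}

\begin{definition}
The estimator $\cA$ is \emph{$(n,\eta,\alpha)$-robust} if, for all $P\in\cP$, the following holds with probability at least $1-10^{-5}$ over $X\sim P^n$.
Every $X'$ obtained by replacing at most $\eta n$ records of $X$ satisfies $\Pr_{\cA}[\|\cA(X')-\theta(P)\|\le\alpha]\ge1-10^{-3}$.
\end{definition}

These success probabilities can be reached from, say, $0.9$ by the usual median trick, at a constant-factor cost in $n$, $\eta$, and $\alpha$.

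\begin{lemma}\label{lem:robust}
If $\cA$ is $(n,\eta,\alpha)$-robust, then running $\cA$ on a uniformly random ordered $n$-tuple of distinct input positions is $(2n,\eta/200,\alpha)$-resilient.
\end{lemma}
\begin{proof}
Let $X\sim P^m$ with $m\ge2n$.
By Markov's inequality, with probability at least $0.99$ the robustness guarantee fails for at most a $10^{-3}$ fraction of the $n$-tuples.
Fix such an $X$ and a deleted set $R$ with $|R|\le\eta m/200$.
Draw a uniform tuple from $[m]$, and replace its entries in $R$ by random distinct unused positions outside $R$.
By symmetry, the result is a uniform tuple from $[m]\setminus R$.
More than $\eta n$ entries are replaced with probability at most $1/200$.
The total failure probability is at most $10^{-3}+1/200+10^{-3}<0.01$.
\end{proof}

\section{Privately Averaging a Black Box}

This section contains our main tool and makes no statistical assumptions.
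Section~\ref{sec:alg} describes the mechanism, Section~\ref{sec:lemmas} bounds its sensitivity, and Section~\ref{sec:privacy} deduces its guarantees.

Fix a dataset indexed by $[N]$.
We are given a procedure that, on input $S\subseteq[N]$, reads only the records in $S$ and returns a random vector in the Euclidean unit ball of $\R^d$.
Let $f(S)$ be the mean of this vector.

\subsection{The Mechanism}\label{sec:alg}

\textbf{Parameters.}
Fix an integer $k\ge1$, and let $\sigma,\beta\in(0,1/4]$ and $\eps\in(0,1]$.
For a sufficiently large constant $C_k$, set
\[
K=\left\lceil C_k\ln^4\frac{N}{\sigma\beta}\right\rceil,\qquad
\Delta=K^{2^{k-1}},\qquad p=\Delta^{-(k+3)}.
\]
Let $\gamma$ be any number satisfying
\begin{equation}\label{eq:gamma}
0<\gamma\le\frac{\sigma^{2/(k+1)}}{10\Delta^2}.
\end{equation}
The \emph{budgets} are $B_m=\sigma^2K^{-2^{m-1}}$ for $1\le m\le k+1$. They satisfy
\begin{equation}\label{eq:budgets}
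B_1=\frac{\sigma^2}K,\qquad B_k=\frac{\sigma^2}\Delta,\qquad B_{k+1}=\frac{\sigma^2}{\Delta^2},\qquad B_{m+1}=\frac{B_m^2}{\sigma^2}.
\end{equation}
Let $T$ be the least power of two with $T\ge2/B_k$, and put
\[
h=1+\log_2T,\qquad \Gamma^2=32h\ln(2TN^k/\beta),\qquad \zeta=B_{k+1}/(4N^k).
\]

\medskip
\noindent\textbf{Influences.}
For $A,I,J\subseteq[N]$, define
\[
\Phi(A)=\E_{S\sim_\gamma A}f(S),\qquad
u_J(A)=\sum_{Q\subseteq J}(-1)^{|Q|}\Phi(A\setminus Q),\qquad
\ell_I(A)=\sum_{J\supseteq I,\ |J|\le k}\|u_J(A)\|_2^2.
\]
Thus $u_J$ measures the interaction among the users in $J$, and $\ell_I$ collects the low-order interactions that involve all of $I$.
We abbreviate $\ell_{\{i\}}$ to $\ell_i$.

\medskip
\noindent\textbf{Banning.}
The mechanism first selects a set $V\subseteq[N]$ of participants.
A \emph{group} is a subset of $V$ of size between $1$ and $k$, so there are at most $N^k$ groups.
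In round $t$, the mechanism has a family $\cH_t$ of banned groups. Define
\[
\pi_t(Z)=Z\setminus\bigcup\{I\in\cH_t:I\subseteq Z\}.
\]
The quantities of interest in round $t$ are the average $F_t$ and the \emph{loads} $\lambda_t(I)$:
\[
F_t=\E_{Z\sim_pV}\,\Phi(\pi_t(Z)),\qquad
\lambda_t(I)=\E_{Z\sim_pV}\,\ell_I(\pi_t(Z)).
\]
We write $\Lambda_t(I)=\frac1T\sum_{s\le t}\lambda_s(I)$ and $\Lambda(I)=\Lambda_T(I)$.

\begin{algorithm}[htb]
\caption{Private Subsample Averaging}\label{alg:avg}
\begin{algorithmic}[1]
\State Draw $V\sim_{\eps/4}[N]$, and let $\cH_1=\emptyset$.
\For{$t=1,\dots,T$}
\State With fresh randomness, compute estimates $\widehat F_t$ of $F_t$ and $\widehat\lambda_t(I)$ of $\lambda_t(I)$ for all groups $I$.\label{ln:mc}
\State Draw $Y_t\sim\cN(\widehat F_t,\,\sigma^2T\,\mathbb I)$.
\For{each group $I$}
\State For each dyadic interval $W\subseteq[T]$ ending at $t$, draw
\Statex \hspace{5em}$y_{I,W}\sim\cN\big(\frac1T\sum_{s\in W}\widehat\lambda_s(I),\ B_{|I|}^2/\Gamma^2\big)$.
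\State Let $\widetilde\Lambda_t(I)$ be the sum of $y_{I,W}$ over the at most $h$ dyadic intervals partitioning $[t]$.
\EndFor
\State Let $\cH_{t+1}=\cH_t\cup\{I:\widetilde\Lambda_t(I)>B_{|I|}\}$.
\EndFor
\State \Return $Y=\frac1T\sum_tY_t$.
\end{algorithmic}
\end{algorithm}

Line~\ref{ln:mc} is implemented by sampling.
Since $u_J(A)=\E_{S\sim_\gamma A}\sum_{Q\subseteq J}(-1)^{|Q|}f(S\setminus Q)$, we get an unbiased estimate of $u_J(A)$, of norm at most $2^k$, from at most $2^k$ calls.
The inner product of two independent such estimates is an unbiased estimate of $\|u_J(A)\|_2^2$.
Drawing $Z$ and summing over $J$ gives an unbiased estimate of $\lambda_t(I)$ bounded by $(4N)^k$, and $F_t$ is estimated directly.
By Hoeffding's inequality, $\mathrm{poly}((4N)^k,d,1/\zeta,\ln(T/\beta))$ repetitions give the following guarantee.
For any $V$ and $\cH_t$, with probability at least $1-\beta/T$,
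\begin{equation}\label{eq:mc}
\|\widehat F_t-F_t\|_2\le\zeta\quad\text{and}\quad|\widehat\lambda_t(I)-\lambda_t(I)|\le\zeta\ \text{ for all groups }I.
\end{equation}

\begin{theorem}\label{thm:avg}
Algorithm~\ref{alg:avg} is $(\eps,\beta)$-DP and runs in time $\mathrm{poly}((4N)^k,d,\Delta/\sigma)$.
Moreover, for every dataset and every value of $V$, there is a standard Gaussian vector $g$, defined in terms of the run, such that the following holds with probability at least $1-2\beta$.
There are a set $U\subseteq V$ with $|U|\le\gamma\Delta^2/\sigma^2$ and a distribution over pairs $(S_0,S)$ with
\[
S_0\sim_{p\gamma}V,\qquad S_0\setminus U\subseteq S\subseteq S_0,\qquad \|Y-\E f(S)-\sigma g\|_2\le\sigma^2.
\]
\end{theorem}

\subsection{The Main Lemmas}\label{sec:lemmas}

We start with the basic properties of the interactions.

\begin{lemma}\label{lem:fourier}
For all $A,J,R\subseteq[N]$:
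\begin{enumerate}
\item $u_J(A)=0$ unless $J\subseteq A$.
\item $u_J(A\setminus R)=\sum_{Q\subseteq R}(-1)^{|Q|}u_{J\cup Q}(A)$.
\item $\sum_L(2\gamma)^{-|L|}\|u_L(A)\|_2^2\le1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a set function $\phi$, let $\partial_j\phi(A)=\phi(A)-\phi(A-j)$.
These operators commute, satisfy $\partial_j^2=\partial_j$, and give $u_J=\prod_{j\in J}\partial_j\Phi$.
Part 1 holds because $\partial_j\phi(A)=0$ for $j\notin A$.
Part 2 holds because deleting $R$ is the operator $\prod_{j\in R}(1-\partial_j)$.

For Part 3, the functions $\chi_L(S)=\prod_{j\in L}(\mathbf 1\{j\in S\}-\gamma)/\sqrt{\gamma(1-\gamma)}$, for $L\subseteq A$, are orthonormal under $S\sim_\gamma A$.
For a function $\phi$ of one $\gamma$-biased bit, we have
\[
\E\phi-\phi(0)=\gamma(\phi(1)-\phi(0)),\qquad \E[\chi\phi]=\sqrt{\gamma(1-\gamma)}\,(\phi(1)-\phi(0)).
\]
Applying this in each coordinate of $L$ gives $u_L(A)=(\gamma/(1-\gamma))^{|L|/2}\,\E[\chi_L(S)f(S)]$.
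Now use Parseval's identity, $\|f\|_2\le1$, and $\gamma\le1/2$.
\end{proof}

Part 3 has two consequences.
First, counting the subsets of each $J$ gives
\begin{equation}\label{eq:total}
\ell_I(A)\le2\gamma\ \ (I\ne\emptyset),\qquad
\sum_{I\neq\emptyset}\ell_I(A)\le2^{k+1}\gamma,\qquad
\sum_{I\ni i}\ell_I(A)\le2^{k-1}\ell_i(A).
\end{equation}
Second, high-order interactions are negligible. By~\eqref{eq:gamma}, we have $10\gamma\Delta\le1$ and
\begin{equation}\label{eq:tail}
\sum_{|L|>k}(5\Delta)^{|L|}\|u_L(A)\|_2^2\le(10\gamma\Delta)^{k+1}\le B_{k+1}.
\end{equation}

Next, we measure how the interactions change when users are removed. Let
\[
\rho_I(A,A')=\sum_{J\supseteq I,\ |J|\le k}\|u_J(A)-u_J(A')\|_2^2 .
\]
Sums over $I$ below include $I=\emptyset$ unless we say otherwise.

\begin{lemma}\label{lem:removal}
For every $A$, the following hold.
\begin{enumerate}
\item If $i\notin I$, then $\rho_I(A,A-i)\le2\ell_{I+i}(A)+2B_{k+1}$.
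\item $\sum_{I\not\ni i}\rho_I(A,A-i)\le2^{k+1}(\ell_i(A)+B_{k+1})$.
\item If $|R|\le\Delta$, then $\sum_I\rho_I(A,A\setminus R)\le2(5\Delta)^k\sum_{j\in R}\ell_j(A)+2B_{k+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:fourier}, $u_J(A)-u_J(A-i)=u_{J+i}(A)$.
The map $J\mapsto J+i$ is at most two-to-one, so
\[
\rho_I(A,A-i)\le2\sum_{L\supseteq I+i,\ |L|\le k+1}\|u_L(A)\|_2^2 .
\]
The terms with $|L|=k+1$ are bounded by~\eqref{eq:tail}, which gives Part 1.
Each $L$ occurs for at most $2^k$ sets $I\not\ni i$, which gives Part 2.

For Part 3, we have $\sum_{\emptyset\ne Q\subseteq R}\Delta^{-|Q|}\le e-1\le2$.
Lemma~\ref{lem:fourier} and the Cauchy--Schwarz inequality therefore give
\[
\|u_J(A)-u_J(A\setminus R)\|_2^2\le2\sum_{\emptyset\neq Q\subseteq R}\Delta^{|Q|}\|u_{J\cup Q}(A)\|_2^2 .
\]
A set $L$ equals $J\cup Q$ for at most $5^{|L|}$ triples $(I,J,Q)$ with $I\subseteq J$. Hence
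\[
\sum_I\rho_I(A,A\setminus R)\le2\sum_{L\cap R\neq\emptyset}(5\Delta)^{|L|}\|u_L(A)\|_2^2 .
\]
Split this sum according to whether $|L|\le k$, and apply~\eqref{eq:tail}.
\end{proof}

We now show that the counters enforce the budgets while banning few groups.
Let $\cG$ be the event that~\eqref{eq:mc} holds in every round, and that the Gaussian noise in every $\widetilde\Lambda_t(I)$ is at most $B_{|I|}/4$ in absolute value.
This noise has variance at most $hB_{|I|}^2/\Gamma^2$.
By the choice of $\Gamma$ and a union bound, $\Pr[\cG]\ge1-2\beta$ for every $V$.

\begin{lemma}\label{lem:budgets}
On the event $\cG$, the following hold.
\begin{enumerate}
\item $\Lambda(I)\le2B_{|I|}$ for every group $I$.
\item Each user shares a banned group with at most $\Delta$ other users.
\item The union $U$ of all banned groups has size at most $\gamma\Delta^2/\sigma^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
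Since $\zeta\le B_k/4$, we have $|\widetilde\Lambda_t(I)-\Lambda_t(I)|\le B_{|I|}/2$ for all $t$ and $I$.
If $I\in\cH_t$, then no set $\pi_t(Z)$ contains $I$, so $\lambda_t(I)=0$ by Lemma~\ref{lem:fourier}.
Let $t\le T$ be the last round with $I\notin\cH_t$.
Then $\Lambda_{t-1}(I)\le\frac32B_{|I|}$.
By~\eqref{eq:total}, round $t$ adds at most $1/T\le B_k/2$. This proves Part 1.

Every banned group has $\Lambda(I)\ge B_{|I|}/2\ge B_k/2$.
By~\eqref{eq:total} and Part 1, $\sum_{I\ni i}\Lambda(I)\le2^kB_1$.
So user $i$ lies in at most $2^{k+1}B_1/B_k=2^{k+1}\Delta/K$ banned groups.
Likewise, $\sum_{I\ne\emptyset}\Lambda(I)\le2^{k+1}\gamma$, so at most $2^{k+2}\gamma\Delta/\sigma^2$ groups are banned in all.
Parts 2 and 3 follow because groups have size at most $k$ and $\Delta\ge K\ge k2^{k+2}$.
\end{proof}

The next lemma is the heart of the privacy analysis.
Fix a run and a user $i\in V$.
Let $F_t^-$ and $\lambda_t^-(I)$ be defined like $F_t$ and $\lambda_t(I)$, but with $Z\sim_pV-i$.
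They depend only on the records in $V-i$ and on the groups of $\cH_t$ that do not contain $i$.
For a group $I\not\ni i$, let
\[
s_I=\frac1T\sum_t|\lambda_t(I)-\lambda_t^-(I)| .
\]

\begin{lemma}\label{lem:sens}
Let $c_k=32\cdot5^k$. On the event $\cG$,
\[
\frac1{\sigma^2T}\sum_t\|F_t-F_t^-\|_2^2\le\frac{c_k}K
\qquad\text{and}\qquad
\sum_{\text{\rm groups }I\not\ni i}\frac{s_I^2}{B_{|I|}^2}\le\frac{3c_k^2}K .
\]
\end{lemma}
\begin{proof}
With the run fixed, draw $t$ uniformly from $[T]$ and $Z\sim_pV-i$.
In this proof, $\E$ refers to these two draws. Put
\[
A=\pi_t(Z),\qquad A'=\pi_t(Z+i),\qquad C=A'-i .
\]
Adding $i$ to $Z$ can only trigger additional banned groups, and all of them contain $i$.
Hence $C=A\setminus R$, where $R$ is contained in the set $R^*$ of users who share a banned group with $i$ at the end of the run.
By Lemma~\ref{lem:budgets}, $|R^*|\le\Delta$.

A set drawn from $V$ at rate $p$ has the law of $Z+i$ with probability $p$, and the law of $Z$ otherwise.
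Since $p\le1/2$, Lemma~\ref{lem:budgets} gives, for every group $I$,
\begin{equation}\label{eq:cond}
p\,\E\ell_I(A')\le\Lambda(I)\le2B_{|I|},\qquad \E\ell_I(A)\le2\Lambda(I)\le4B_{|I|} .
\end{equation}
For $I\subseteq V-i$ with $0\le|I|\le k$, let $a_I=p\,\E\rho_I(A,A')$.
We claim that
\begin{equation}\label{eq:a}
a_I\le c_kB_{|I|+1}\qquad\text{and}\qquad\sum_Ia_I\le c_kB_1 .
\end{equation}
To see this, use $\rho_I(A,A')\le2\rho_I(A',C)+2\rho_I(A,C)$.
The first term is the direct effect of user $i$.
By Parts 1 and 2 of Lemma~\ref{lem:removal} and by~\eqref{eq:cond},
\[
2p\,\E\rho_I(A',C)\le8B_{|I|+1}+4B_{k+1},\qquad
2p\sum_I\E\rho_I(A',C)\le12\cdot2^kB_1 .
\]
Here we used that $\ell_{I+i}=0$ when $|I|=k$.
The second term is the effect of the users whom $i$ causes to be dropped.
By Part 3 of Lemma~\ref{lem:removal}, by~\eqref{eq:cond} for each $j\in R^*$, and by the choice of $p$,
\[
2p\sum_I\E\rho_I(A,C)\le2p\left(2(5\Delta)^k\cdot\Delta\cdot4B_1+2B_{k+1}\right)\le20\cdot5^kB_{k+1}.
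\]
Adding these bounds proves~\eqref{eq:a}.

For each $t$, we have $F_t-F_t^-=p\,\E_Z[\Phi(A')-\Phi(A)]$, and $\Phi=u_\emptyset$.
By Jensen's inequality,
\[
\frac1T\sum_t\|F_t-F_t^-\|_2^2\le p^2\,\E\rho_\emptyset(A,A')\le a_\emptyset\le c_kB_1=\frac{c_k\sigma^2}K .
\]
This is the first assertion.

Similarly, $\lambda_t(I)-\lambda_t^-(I)=p\,\E_Z[\ell_I(A')-\ell_I(A)]$.
The quantity $\ell_I$ is the squared norm of the vector $(u_J)_{J\supseteq I,|J|\le k}$, so
\[
|\ell_I(A')-\ell_I(A)|\le2\sqrt{\ell_I(A)\,\rho_I(A,A')}+\rho_I(A,A').
\]
Let $m=|I|\ge1$.
The Cauchy--Schwarz inequality and~\eqref{eq:cond} give $s_I\le4\sqrt{pB_ma_I}+a_I$.
Using~\eqref{eq:a}, then~\eqref{eq:budgets} and $p\le1/\Delta$, we get
\[
\frac{s_I^2}{B_m^2}\le a_I\left(\frac{32p}{B_m}+\frac{2c_kB_{m+1}}{B_m^2}\right)\le\frac{(32+2c_k)\,a_I}{\sigma^2}\le\frac{3c_ka_I}{\sigma^2}.
\]
Summing over $I$ and applying~\eqref{eq:a} once more gives the second assertion.
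\end{proof}

\subsection{From the Lemmas to Privacy}\label{sec:privacy}

\begin{proof}[Proof of Theorem~\ref{thm:avg}]
The running time follows from the implementation of Line~\ref{ln:mc}.

\emph{The output.}
Let $g=\frac1{\sigma T}\sum_t(Y_t-\widehat F_t)$, which is a standard Gaussian vector.
Suppose that $\cG$ holds, and take $U$ from Lemma~\ref{lem:budgets}.
Draw $t$ uniformly from $[T]$, then $Z\sim_pV$ and $S_0\sim_\gamma Z$, and let $S=S_0\cap\pi_t(Z)$.
Then $S_0\sim_{p\gamma}V$ and $S_0\setminus U\subseteq S\subseteq S_0$.
Also $\E f(S)=\frac1T\sum_tF_t$, so~\eqref{eq:mc} gives $\|Y-\E f(S)-\sigma g\|_2\le\zeta\le\sigma^2$.

\emph{Privacy with respect to adding a participant.}
Fix $V$ and $i\in V$.
We compare the run with participants $V$, whose law we call $P$, to the run with participants $V-i$, whose law we call $Q$.
Define the \emph{view} to consist of all the $Y_t$ and all the $y_{I,W}$ with $i\notin I$, in the order in which they are drawn.
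Let $\omega$ consist of the Gaussian noise in the counters of the groups that contain $i$, together with independent random strings for Line~\ref{ln:mc} in each of the two runs.

Given $\omega$ and the earlier entries of the view, each run's state is determined, and its next entry is Gaussian.
So Lemma~\ref{lem:gauss} applies.
The decisions to ban groups that do not contain $i$ are the same function of the view in both runs.
Therefore, along any view, the second run computes estimates of $F_t^-$ and $\lambda^-_t(I)$.

Let the view be drawn from $P$.
With probability at least $1-3\beta$, the event $\cG$ holds and the second run's estimates along this view are all accurate to within $\zeta$.
This is because the random string for each round is independent of the earlier view.
We bound $\kappa$ on this event.
The dyadic intervals of a given length partition $[T]$, and there are $h$ lengths.
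So the counters of a group $I$ contribute at most $h\Gamma^2(s_I+2\zeta)^2/B_{|I|}^2$.
By Lemma~\ref{lem:sens} and the choice of $\zeta$,
\begin{align*}
\kappa&\le\frac1{\sigma^2T}\sum_t\left(\|F_t-F_t^-\|_2+2\zeta\right)^2+h\Gamma^2\sum_{\text{groups }I\not\ni i}\frac{(s_I+2\zeta)^2}{B_{|I|}^2}\\
&\le\frac{2c_k+1}K+h\Gamma^2\,\frac{6c_k^2+1}K\ \le\ \frac{10c_k^2h\Gamma^2}K .
\end{align*}
We have $h\Gamma^2\ln(1/\beta)=O_k\big((\ln\frac N{\sigma\beta}+\ln K)^4\big)$.
So, if $C_k$ is large enough, $\kappa\le1/(8\ln(1/\beta))$.
The output is a function of the view, and Lemma~\ref{lem:gauss} gives
\begin{equation}\label{eq:oneside}
P(Y\in E)\le e\,Q(Y\in E)+4\beta\qquad\text{for every event }E.
\end{equation}

\emph{Differential privacy.}
Let $X$ and $X'$ differ in record $i$, and let $x=\eps/4$.
Let $q$ be the probability that $Y\in E$ given $i\notin V$.
It is the same for both datasets, since record $i$ is then never read.
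Averaging~\eqref{eq:oneside} over $V-i$ gives
\[
\Pr_X[Y\in E]\le(1-x)q+x(eq+4\beta)\le(1+2x)q+\beta,\qquad \Pr_{X'}[Y\in E]\ge(1-x)q .
\]
Since $x\le1/4$, we have $(1+2x)/(1-x)\le1+4x\le e^\eps$. This completes the proof.
\end{proof}

\section{Private Estimation from Resilient Estimation}

We begin by stating our main result.

\begin{theorem}\label{thm:main}
Fix an integer $k\ge1$.
Let $\cA$ be an $(n,\eta,\alpha)$-resilient estimator for $(\cP,\theta)$, in a norm of effective dimension $D$.
For all $\eps\in(0,1]$ and $\delta\in(0,1/2)$, there is an $(\eps,\delta)$-DP algorithm $M$ that takes
\[
N\le\frac{nD^{1/(k+1)}+\sqrt{nD/\eta}}{\eps}\cdot\left(\log\frac{2nD}{\eta\eps\delta}+2\right)^{O_k(1)}
\]
samples and satisfies $\Pr_{X\sim P^N,\,M}[\|M(X)-\theta(P)\|\le2\alpha]\ge1-\delta$ for every $P\in\cP$.
It is given only $n,\eta,\alpha,D,\eps,\delta$ and black-box access to $\cA$ and the norm, and it runs in time $N^{O(k)}$.
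It is private whether or not $\cA$ is resilient.
\end{theorem}

The proof has two steps.
We first use Algorithm~\ref{alg:avg} to shrink a public ball containing $\theta(P)$ by a constant factor.
We then find a crude initial ball and iterate.

Let $\beta\le1/4$ and $\sigma=1/(150\sqrt{D\ln(1/\beta)})$.
For a sample size $N_0$, let $\Delta$ and $p$ be as in Section~\ref{sec:alg}.
Let $\gamma$ be the largest reciprocal of an integer that satisfies both~\eqref{eq:gamma} and $\gamma\le\sigma\sqrt{\eta n}/10$.
Choose the least $N_0$ with
\begin{equation}\label{eq:N0}
N_0\ge\frac{800\,n}{\eps p\gamma}.
\end{equation}
The right-hand side is at most $\eps^{-1}(nD^{1/(k+1)}+\sqrt{nD/\eta})$ times a fixed power, depending on $k$, of $\ln(N_0D/\beta)$.
So $N_0$ exists and satisfies the bound of Theorem~\ref{thm:main}, with $\beta$ in place of $\delta$.

\begin{lemma}\label{lem:shrink}
For every $z\in\R^d$ and $r\ge\alpha$, there is an $(\eps,\beta)$-DP algorithm on $N_0$ samples with the following guarantee.
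If the samples come from $P\in\cP$ and $\|z-\theta(P)\|\le r$, then with probability at least $1-5\beta$ its output $z'$ satisfies $\|z'-\theta(P)\|\le\alpha+r/4$.
\end{lemma}
\begin{proof}
On input $S$, our procedure computes $w=(\cA(X_S)-z)/(2r)$ and returns $w/\max\{1,\|w\|\}$.
This vector lies in the Euclidean unit ball.
We run Algorithm~\ref{alg:avg} with this procedure and output $z'=z+2rY$.
Privacy follows from Theorem~\ref{thm:avg}.

For accuracy, write $\theta=\theta(P)$ and $q=p\gamma$.
Note that $1/q$ is an integer and that $1/q\ge K\ge C_k\ln(1/\beta)$.
By~\eqref{eq:N0} and a Chernoff bound, $q|V|\ge100n$ with probability at least $1-\beta$. Fix such a $V$.

Call a set $S_0\subseteq V$ \emph{faulty} if $|S_0|\ge n$ and the guarantee of Definition~\ref{def:resilient} fails for $X_{S_0}$.
Let $b(X)$ be the probability that $S_0\sim_qV$ is faulty.
Assign each member of $V$ independently and uniformly to one of $1/q$ blocks.
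Each block has the law of $S_0$, so $b(X)$ is the expected fraction of faulty blocks.
For a fixed assignment, the blocks are faulty independently, each with probability at most $0.01$ over $X$.
By Jensen's inequality over the assignment and Hoeffding's lemma,
\[
\E_X\,e^{x(b(X)-0.01)}\le e^{x^2q/8}\qquad\text{for all }x>0 .
\]
Thus $\Pr_X[b(X)>0.02]\le e^{-2\cdot10^{-4}/q}\le\beta$.

With probability at least $1-5\beta$, therefore, three things hold: $b(X)\le0.02$, the conclusion of Theorem~\ref{thm:avg}, and $\sigma\|g\|\le0.02$ (by Fact~\ref{fact:norm}).
Fix such a run, and draw $(S_0,S)$ as in Theorem~\ref{thm:avg}.
Chebyshev's inequality gives $\Pr[|S_0|<n]\le0.011$. Moreover,
\[
\E|S_0\cap U|\le p\gamma\cdot\frac{\gamma\Delta^2}{\sigma^2}\le\frac{\gamma^2}{\sigma^2}\le\frac{\eta n}{100},
\]
so $\Pr[|S_0\cap U|>\eta n]\le0.01$.
If neither of these events occurs and $S_0$ is not faulty, then $X_S$ is a subsample covered by Definition~\ref{def:resilient}.
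Including the coins of $\cA$, we conclude that $\|\cA(X_S)-\theta\|\le\alpha$ except with probability at most $0.06$.

Let $v=(\theta-z)/(2r)$, so that $\|v\|\le1/2$.
When $\cA$ is accurate, $\|w\|\le1$ and the procedure returns a vector within $\alpha/(2r)$ of $v$.
Otherwise it returns a vector within $3/2$ of $v$.
Hence $\|\E f(S)-v\|\le\alpha/(2r)+0.09$.
By Fact~\ref{fact:norm}, the remainder in Theorem~\ref{thm:avg} has norm at most $2\sqrt D\sigma^2\le0.01$. Altogether,
\[
\|z'-\theta\|=2r\|Y-v\|\le\alpha+2r(0.09+0.02+0.01)\le\alpha+r/4 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\beta=c_0(\delta/D)^2$ for a small absolute constant $c_0$.
Partition $\R^d$ into the cubes of a uniformly shifted grid of side $2d\alpha/\beta$.
With probability at least $1-\beta$, the box $\theta(P)+[-\alpha,\alpha]^d$ lies inside one cube.
Run $\cA$ on $O(\ln(1/\beta)/\eps)$ disjoint batches of $n$ samples, and record the cube containing each output.
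Each output lies in the box with probability at least $0.98$, so at least three quarters of them do with probability at least $1-\beta$.
Apply Fact~\ref{fact:mode}, and let $z_0$ be the center of the returned cube, or $0$ if none is returned.
By Fact~\ref{fact:norm}, with probability at least $1-3\beta$,
\[
\|z_0-\theta(P)\|\le r_0:=4\sqrt D\,d^{3/2}\alpha/\beta .
\]

Now apply Lemma~\ref{lem:shrink} $s=\lceil\log_4(2r_0/\alpha)\rceil=O(\log(D/\beta))$ times.
Each application uses fresh samples, the previous output as its center, and the radii $r_{j+1}=\alpha+r_j/4$.
If all steps succeed, the final error is at most $r_s\le\frac43\alpha+r_0/4^s\le2\alpha$.
The total failure probability is at most $(3+5s)\beta\le\delta$.

Each record is used in only one step, which is $(\eps,\beta)$-DP for every value of the earlier outputs.
So the whole algorithm is $(\eps,\delta)$-DP.
It uses $sN_0+O(n\ln(1/\beta)/\eps)$ samples.
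By~\eqref{eq:N0}, each of $d$, $\Delta$, and $1/\sigma$ is at most $N_0^{O(1)}$, so the running time is $N^{O(k)}$.
\end{proof}

Combining Theorem~\ref{thm:main} with Lemma~\ref{lem:robust} gives the transformation for robust estimators.

\begin{corollary}\label{cor:robust}
Fix $c>0$.
Suppose that $(\cP,\theta)$ has a polynomial-time $(n,\eta,\alpha)$-robust estimator, in a polynomial-time computable norm of effective dimension $D$.
Then it has a polynomial-time $(\eps,\delta)$-DP estimator that uses $\tO((nD^c+\sqrt{nD/\eta})/\eps)$ samples and has error at most $2\alpha$ with probability at least $1-\delta$.
\end{corollary}

\section{Comparison with Fingerprinting Lower Bounds}

We use the following lower bound for Gaussian mean estimation.

\begin{theorem}[{\cite{KLSU19}; see \cite[Appendix C]{KMS22}}]\label{thm:kms}
There is a constant $c_1\in(0,1)$ such that the following holds.
Let $\eps\le1$, $\delta\le c_1/(N\sqrt{\ln(2N)})$, and $a\le c_1\sqrt d$.
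Suppose that an $(\eps,\delta)$-DP algorithm $M$ satisfies $\E\|M(X)-\mu\|_2^2\le a^2$ for all $\mu\in[-1,1]^d$, where $X\sim\cN(\mu,\mathbb I)^N$.
Then $N\ge c_1d/(a\eps)$.
\end{theorem}

In the next two propositions the norm is Euclidean, so $D=d$.
We assume that $\eps\le1$, and that $\delta\le\min\{1/n,\ c_2/(N\sqrt{\ln(2N)})\}$ for a small enough constant $c_2$.

\begin{proposition}\label{prop:lb1}
Let $n\le d$ be larger than an absolute constant, and let $\alpha=7\sqrt{d/n}$.
The sample mean is $(n,\frac12,\alpha)$-resilient for the family $\{\cN(\mu,\mathbb I):\mu\in[-1,1]^d\}$.
Every $(\eps,\delta)$-DP algorithm with error $2\alpha$ and failure probability $\delta$ on this family needs $N=\Omega(\sqrt{nd}/\eps)$ samples.
\end{proposition}
\begin{proof}
Take $m\ge n$ samples and a fixed subset of size $s\ge m/2$.
By Gaussian concentration, its mean has error at most $(\sqrt d+\sqrt{2(m+5)})/\sqrt s\le\alpha$, except with probability $e^{-m-5}$.
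A union bound over the at most $2^m$ subsets proves resilience.

Project the output of the private algorithm onto $[-1,1]^d$.
Its mean squared error is then at most $4\alpha^2+4d\delta\le200d/n$.
Apply Theorem~\ref{thm:kms} with $a=15\sqrt{d/n}$.
\end{proof}

\begin{proposition}\label{prop:lb2}
Let $n$ and $d$ be larger than an absolute constant.
There is a task in $\R^d$ that can be solved to some error $\alpha$, with probability $0.99$, from $n$ samples.
Every $(\eps,\delta)$-DP algorithm with error $2\alpha$ and failure probability $\delta$ on this task needs $N=\Omega(n\sqrt d/\eps)$ samples.
\end{proposition}
\begin{proof}
Let $\alpha=c_1\sqrt d/4$, and let $m_0$ be a large constant.
A record is drawn from $\cN(\mu,\mathbb I)$ with probability $m_0/n$, and is blank otherwise.
Here $\mu\in[-1,1]^d$ is the parameter.
Averaging the non-blank records among $n$ samples has error at most $\alpha$ with probability $0.99$.

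Given a private algorithm for this task, we estimate a Gaussian mean from $N'=\lceil32m_0N/(c_1^2n)\rceil$ samples.
Choose the non-blank positions at random, fill them with distinct Gaussian samples, run the algorithm, and project onto $[-1,1]^d$.
If there are more than $N'$ such positions, which has probability at most $c_1^2/32$, output $0$.
This estimator is $(\eps,\delta)$-DP, and its mean squared error is at most $4\alpha^2+4d(\delta+c_1^2/32)\le c_1^2d$.
Theorem~\ref{thm:kms} gives $N'\ge\sqrt d/\eps$, and the claim follows.
\end{proof}

Finally, we return to the covariance of a Gaussian with $\mathbb I\preceq\Sigma\preceq2\mathbb I$.
For any constant spectral error, the empirical covariance is resilient with $n=O(d)$ and constant $\eta$.
Indeed, the standard singular value bound for Gaussian matrices and a union bound show that any $\eta m$ of $m$ samples contribute $O(d+\eta m\ln(e/\eta))$ in spectral norm to $\sum_iX_iX_i^\top$.
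With $D=4d^2$ and $k=3$, Theorem~\ref{thm:main} gives $\tO(d^{3/2}/\eps)$ samples.
This rate was already known for this problem.
It matches the lower bound of~\cite{Nar23}, which extends that of~\cite{KMS22} to constant error, and here it follows from resilience alone.

\section{Conclusions and Open Problems}

We showed that resilient estimators can be made private in polynomial time, as black boxes, with a sample complexity close to the fingerprinting rate $(n+\sqrt{nD})/\eps$.
The result has three limitations, each of which suggests a question.

First, the factor $D^{1/(k+1)}$ is reduced only by raising the running time $N^{O(k)}$, and the logarithmic factors grow quickly with $k$.
Can a fixed polynomial running time achieve $\tO((n+\sqrt{nD})/\eps)$ samples?

Second, our bound multiplies $n$ by $1/\eps$, whereas optimal rates at high accuracy, such as $d/\alpha^2+d/(\alpha\eps)$, are additive.
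It would be interesting to obtain these rates from a black box.

Third, we require a norm that is known in advance, and we obtain only approximate DP.
Extensions to the Mahalanobis norm of an unknown covariance, to total variation distance, and to pure DP remain open.

\begin{thebibliography}{AABKLMS26}\small
\bibitem[AABKLMS26]{AABKLMS26} M. Afzali, H. Ashtiani, A. Bie, G. Kamath, P. Liu, A. Mouzakis, and V. Singhal. Actually, all learnable distribution classes are privately learnable. arXiv:2610.28878, 2026.
\bibitem[AL22]{AL22} H. Ashtiani and C. Liaw. Private and polynomial time algorithms for learning Gaussians and beyond. COLT, 2022.
\bibitem[AUZ23]{AUZ23} H. Asi, J. Ullman, and L. Zakynthinou. From robustness to privacy and back. ICML, 2023.
\bibitem[BDKU20]{BDKU20} S. Biswas, Y. Dong, G. Kamath, and J. Ullman. CoinPress: Practical private mean and covariance estimation. NeurIPS, 2020.
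\bibitem[BUV14]{BUV14} M. Bun, J. Ullman, and S. Vadhan. Fingerprinting codes and the price of approximate differential privacy. STOC, 2014.
\bibitem[CSS11]{CSS11} T.-H. H. Chan, E. Shi, and D. Song. Private and continual release of statistics. ACM Transactions on Information and System Security, 2011.
\bibitem[DKMMN06]{DKMMN06} C. Dwork, K. Kenthapadi, F. McSherry, I. Mironov, and M. Naor. Our data, ourselves: Privacy via distributed noise generation. EUROCRYPT, 2006.
\bibitem[DKSS21]{DKSS21} I. Diakonikolas, D. M. Kane, A. Stewart, and Y. Sun. Outlier-robust learning of Ising models under Dobrushin's condition. COLT, 2021.
\bibitem[DL09]{DL09} C. Dwork and J. Lei. Differential privacy and robust statistics. STOC, 2009.
\bibitem[DMNS06]{DMNS06} C. Dwork, F. McSherry, K. Nissim, and A. Smith. Calibrating noise to sensitivity in private data analysis. TCC, 2006.
\bibitem[DNPR10]{DNPR10} C. Dwork, M. Naor, T. Pitassi, and G. N. Rothblum. Differential privacy under continual observation. STOC, 2010.
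\bibitem[FZ21]{FZ21} V. Feldman and T. Zrnic. Individual privacy accounting via a R\'enyi filter. NeurIPS, 2021.
\bibitem[HKMN23]{HKMN23} S. B. Hopkins, G. Kamath, M. Majid, and S. Narayanan. Robustness implies privacy in statistical estimation. STOC, 2023.
\bibitem[KLSU19]{KLSU19} G. Kamath, J. Li, V. Singhal, and J. Ullman. Privately learning high-dimensional distributions. COLT, 2019.
\bibitem[KMS22]{KMS22} G. Kamath, A. Mouzakis, and V. Singhal. New lower bounds for private estimation and a generalized fingerprinting lemma. NeurIPS, 2022.
\bibitem[KMV22]{KMV22} P. K. Kothari, P. Manurangsi, and A. Velingker. Private robust estimation by stabilizing convex relaxations. COLT, 2022.
\bibitem[KPRU14]{KPRU14} M. Kearns, M. Pai, A. Roth, and J. Ullman. Mechanism design in large games: Incentives and privacy. ITCS, 2014.
\bibitem[LKO22]{LKO22} X. Liu, W. Kong, and S. Oh. Differential privacy and robust statistics in high dimensions. COLT, 2022.
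\bibitem[LRSS25]{LRSS25} E. Linder, S. Raskhodnikova, A. Smith, and T. Steinke. Privately evaluating untrusted black-box functions. STOC, 2025.
\bibitem[Nar23]{Nar23} S. Narayanan. Better and simpler lower bounds for differentially private statistical estimation. arXiv preprint, 2023.
\bibitem[NRS07]{NRS07} K. Nissim, S. Raskhodnikova, and A. Smith. Smooth sensitivity and sampling in private data analysis. STOC, 2007.
\bibitem[OD14]{OD14} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem[PH24]{PH24} V. S. Portella and N. Harvey. Lower bounds for private estimation of Gaussian covariance matrices under all reasonable parameter regimes. arXiv preprint, 2024.
\bibitem[SCV18]{SCV18} J. Steinhardt, M. Charikar, and G. Valiant. Resilience: A criterion for learning in the presence of arbitrary outliers. ITCS, 2018.
\bibitem[SS25]{SS25} G. F. Steinke and T. Steinke. Privately estimating black-box statistics. arXiv preprint, 2025.
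\bibitem[TCKMS22]{TCKMS22} E. Tsfadia, E. Cohen, H. Kaplan, Y. Mansour, and U. Stemmer. FriendlyCore: Practical differentially private aggregation. ICML, 2022.
\bibitem[Vad17]{Vad17} S. Vadhan. The complexity of differential privacy. In \emph{Tutorials on the Foundations of Cryptography}. Springer, 2017.
\end{thebibliography}

\end{document}
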